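\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\cs}{C^*_r}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\up}{\mathord{\uparrow}}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\pr}{\par\noindent{\em Proof}:\ }
\newcommand{\qef}{\hfill\rule{.3em}{1.6ex}}
\newcommand{\no}[1]{\par\medskip\noindent{\bf #1\ }}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf \S #1}\par\nopagebreak}

\begin{document}

\title{Primitive ideal spaces of Fell bundles over groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A saturated Fell bundle $E$ over a groupoid $\Gm$ (see \cite{Ku2})
amounts to an action of $\Gm$ by Morita equivalences on the C*-algebra
$C_0(E^0)$ lying over the unit space. Morita equivalence preserves
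primitive ideal spaces, so $\Gm$ acts in the ordinary sense on
$\Prim C_0(E^0)$ (see \cite{IW}). We determine the $\Gm$-spaces which
arise in this way. When $\Gm$ is a point, this is the old problem of
characterizing the primitive ideal spaces of separable C*-algebras in
topological terms. It has been known since the 1960s that such a space
is second countable, locally compact and sober. We show that there is
no further restriction, either on the space or on the action. Moreover,
the algebra may always be taken to be that of an amenable principal
r-discrete groupoid, so that it is nuclear and has a diagonal in the
sense of \cite{Ku1}.

Bratteli and Elliott solved the problem for spaces with a base of
compact open sets; these are the primitive ideal spaces of AF algebras
\cite{BE}. The closest earlier work is that of Harnisch and Kirchberg
\cite{HK}. They showed that a sober space is the primitive ideal space
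of a separable nuclear C*-algebra exactly when it receives a suitable
map from a locally compact Polish space (see 2.7). This left open
Kirchberg's question whether every second countable, locally compact,
sober space occurs (see \cite{HK}, \cite{Ki}). Pagliero \cite{Pa} has
lifted actions of locally compact groups on spaces already known to be
primitive ideal spaces of separable nuclear C*-algebras. For groupoid
models of simple C*-algebras see \cite{Li}, \cite{SW} and \cite{BK}.

Several of our tools are borrowed. The coding of points by sequences of
basic open sets is familiar from descriptive set theory (cf.\ \cite{dB}),
and the selection arguments follow Michael \cite{M1}, \cite{M2}. The
groupoid is the path groupoid of a topological graph (see \cite{Ka},
\cite{Y}). Infinite multiplicity is used to control ideals as in
\cite{Ku3} and \cite{HK}, and isotropy is removed by an odometer
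(cf.\ \cite{BCSS}, \cite{SW}). The main new step is in 2.4--2.6. The
coding space need not be locally compact, so we replace it by a
one-parameter family of compact subsets. Each small increase of the
parameter makes room to code a whole neighborhood of any point coded
before.

The necessary background is collected in \S 1. In \S 2 we show that every
space of the kind above has a one-dimensional locally compact Hausdorff
resolution (Th.\ 2.6). The groupoid is built from this resolution in \S 3.
In \S 4 we characterize the primitive ideal spaces of separable
C*-algebras (Th.\ 4.1) and of Fell bundles (Th.\ 4.2). It follows that
every separable nuclear $\Ot$-absorbing C*-algebra which is unital or
stable has a diagonal (Cor.\ 4.4). In \S 5 we show that, for r-discrete
$\Gm$, the C*-algebra of the resulting Fell bundle is Morita equivalent to
that of an amenable principal groupoid, whether or not $\Gm$ is amenable.

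\sect{1\ \ Preliminaries}

\no{1.1} Groupoids are second countable, locally compact and Hausdorff,
and have Haar systems; in particular, the range and source maps $r,s$ are
open. A groupoid is r-discrete (or \'etale) if these maps are local
homeomorphisms, and principal if its isotropy groups are trivial. Its
quasi-orbit space is the quotient of the unit space in which units with
the same orbit closure are identified.

\no{1.2} Let $X$ be a topological space. Compact sets are not required to
be Hausdorff, and $X$ is called locally compact if every point has a base
of compact neighborhoods. It is {\em sober} if every nonempty irreducible
closed set is the closure of a unique point. An order isomorphism between
the lattices of open sets of two sober spaces is induced by a unique
homeomorphism. Following Kirchberg, we call a second countable, locally
compact, sober space a {\em Dini space}. If $A$ is a separable C*-algebra,
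then $\Prim A$ is a Dini space (see \cite[\S 3.3]{D2} and \cite{D1}).

Write $x\le x'$ if $x$ lies in the closure of $\{x'\}$, that is, if every
open set containing $x$ contains $x'$. For $C\subset X$ put
$$\up C=\{x'\in X: x\le x' \text{ for some } x\in C\}.$$
Maps into $X$ are compared pointwise. For open sets write $U\ll V$ if
$U\subset C\subset V$ for some compact set $C$. In this case every open
cover of $V$ has a finite subfamily which covers $U$.

\no{1.3} A $\Gm$-space is a space $X$ with a continuous map
$\rho:X\to\Gm^0$ and a continuous action $(\gm,x)\mapsto\gm x$ defined on
$\Gm*X=\{(\gm,x):s(\gm)=\rho(x)\}$. The fibers of $\rho$ are closed, and
each $\gm$ acts as a homeomorphism between two of them. Hence $x\le x'$
implies $\rho(x)=\rho(x')$ and $\gm x\le\gm x'$.

The action map is open. Indeed, it is the composite of the homeomorphism
$(\gm,x)\mapsto(\gm,\gm x)$ onto $\{(\gm,x):r(\gm)=\rho(x)\}$ with a
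pull-back of the open map $r$. Thus $N\cdot W$ is open whenever
$N\subset\Gm$ and $W\subset X$ are open.

\no{1.4} Fell bundles are defined in \cite[\S 2]{Ku2}. All our bundles are
separable. As in \cite{MW}, we allow the norm to be upper semicontinuous,
and we call the bundle continuous if its norm is continuous. If $E$ is
saturated, the equivalence bimodules $E_\gm$ make $\Prim C_0(E^0)$ into a
$\Gm$-space (see \cite[\S 2]{IW}), which we call the {\em spectrum} of $E$.

An action of $\Gm$ on a $C_0(\Gm^0)$-algebra $A$ is an isomorphism
$\alpha:s^*A\to r^*A$ of $C_0(\Gm)$-algebras whose fibers satisfy
$\alpha_{\gm_1\gm_2}=\alpha_{\gm_1}\alpha_{\gm_2}$. The semi-direct product
$E=\Gm\times_\alpha A$ (see \cite[2.5v]{Ku2}) is a saturated Fell bundle
with $C_0(E^0)=A$. The action on its spectrum is
$\gm\cdot\ker\psi=\ker(\psi\circ\alpha_\gm^{-1})$, where $\psi$ is an
irreducible representation of $A_{s(\gm)}$. Recall that a
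$C_0(\Gm^0)$-algebra $A$ is a continuous bundle if and only if the map
$\Prim A\to\Gm^0$ is open (see \cite[App.\ C]{W}).

\no{1.5} By a zero-dimensional space we mean a separable metrizable space
with a base of clopen sets. We use two properties of such a space $Z$.
\begin{itemize}
\item[i] If $(Z_j)$ is a finite open cover of $Z$, there is a locally
constant function $z\mapsto j(z)$ with $z\in Z_{j(z)}$.
\item[ii] If $N\to N'$ is an open continuous surjection of second
countable locally compact Hausdorff spaces, then every continuous map
$Z\to N'$ lifts to a continuous map $Z\to N$. This is a case of Michael's
zero-dimensional selection theorem \cite{M1}.
\end{itemize}
Among separable metrizable spaces, the property of having covering
dimension at most one passes to subspaces, to countable unions of closed
subspaces, to products with zero-dimensional spaces, and to limits of
inverse sequences (see \cite[Ch.\ 1]{En}).

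\no{1.6} Let $\Om$ be a second countable locally compact Hausdorff space,
and let $T$ be a local homeomorphism from an open subset of $\Om$ into
$\Om$. Then
$$R(T)=\{(\om,m-n,\om'): m,n\ge0,\ T^m\om=T^n\om'\}$$
is an amenable r-discrete groupoid with unit space $\Om$ (see \cite{De},
\cite[\S 2]{Re2}). A basic open set is obtained by fixing $m,n$ and
restricting $\om,\om'$ to open sets.

\no{1.7} Let $R$ be an amenable principal r-discrete groupoid. Then
$\cs(R)$ is separable and nuclear, and $C_0(R^0)$ is a diagonal in it (see
\cite{Ku1}). The map $M\mapsto\cs(R|_M)$ is an order isomorphism from the
open invariant subsets of $R^0$ onto the closed ideals of $\cs(R)$. The
corresponding quotient is the C*-algebra of the restriction of $R$ to
$R^0\setminus M$ (see \cite[\S 4]{Re1}).

\sect{2\ \ Resolutions of Dini spaces}

Throughout this section $X$ is a nonempty Dini space.

\no{2.1 Def:} Let $P$ be a second countable locally compact Hausdorff
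space and let $\pi:P\to X$ be continuous. An open set $O\subset P$
{\em covers} an open set $W\subset X$ if, for every zero-dimensional space
$Z$ and every continuous $g:Z\to W$, there is a continuous
$\sigma:Z\to O$ with $\pi\sigma\le g$. We call $(P,\pi)$ a
{\em resolution} of $X$ if the following conditions hold.
\begin{itemize}
\item[i] Every open neighborhood of a point $p\in P$ covers some open
neighborhood of $\pi(p)$.
\item[ii] If $W\subset X$ is open and $x\in W$, there is $p\in P$ with
$\pi(p)\in W$ and $\pi(p)\le x$.
\item[iii] There are a zero-dimensional space $Y$, a continuous map
$f:Y\to X$, and countably many continuous maps $\zeta$ from open subsets
of $P$ to $Y$, called {\em charts}, such that $f\zeta\le\pi$ for every
chart, and each $p\in P$ satisfies $f\zeta(p)=\pi(p)$ for some chart.
\end{itemize}
If $O$ covers $W$, then it covers every open subset of $W$. Taking $Z$ to
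be a point, one also sees that $W\subset\up\pi(O)$.

\no{2.2} Fix a countable base $\B$ of $X$ which is closed under finite
unions. Let $(B_n,B_n')_{n\ge1}$ be a sequence in which every pair of
members of $\B$ occurs infinitely often. Let $(U_j,V_j)_{j\ge1}$ list,
possibly with repetitions, all pairs of nonempty members of $\B$ with
$U_j\ll V_j$. By local compactness, if $x$ lies in an open set $W$, there
is $j$ with $x\in U_j$ and $V_j\ll W$.

Write $i\to_n j$ if both of the following hold:
\begin{itemize}
\item[i] $V_j\ll V_i$;
\item[ii] if $V_i\subset B_n\cup B_n'$, then $V_j\subset B_n$ or
$V_j\subset B_n'$.
\end{itemize}
Apply the preceding observation with $W=V_i$ or, in case
$V_i\subset B_n\cup B_n'$, with $W=V_i\cap B_n$ and $W=V_i\cap B_n'$. This
gives, for all $i$ and $n$,
\begin{equation}\label{cover}
V_i=\bigcup\{U_j: i\to_n j\}.
\end{equation}
Let $Y$ be the set of sequences $y=(y_1,y_2,\dots)$ of positive integers
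with $y_n\to_n y_{n+1}$ for all $n$. It is a closed subset of a countable
product of countable discrete spaces, so it is zero-dimensional.

\no{2.3 Prop:} For each $y\in Y$ there is a unique point $f(y)\in X$ for
which the sets $V_{y_n}$ form a neighborhood base. The map $f:Y\to X$ is
continuous.
\pr Let $\F$ be the family of open sets which contain some $V_{y_n}$. It
contains $X$ and is closed under finite intersections, and
$\emptyset\notin\F$.

Suppose that $B,B'\in\B$ and $B\cup B'\in\F$. There is $n$ with
$(B_n,B_n')=(B,B')$ and $V_{y_n}\subset B\cup B'$. By 2.2ii, either $B$ or
$B'$ lies in $\F$. Since $\B$ is closed under finite unions, it follows by
induction that if a finite union of members of $\B$ lies in $\F$, then so
does one of them.

Now suppose that a union of open sets $W_\lambda$ contains $V_{y_n}$. As
$V_{y_{n+1}}\ll V_{y_n}$, the set $V_{y_{n+1}}$ is covered by finitely many
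members of $\B$, each contained in some $W_\lambda$. Hence some $W_\lambda$
lies in $\F$.

In particular, the union of all open sets not in $\F$ is not in $\F$. Let
$C$ be its complement. An open set lies in $\F$ if and only if it meets
$C$, so $C$ is nonempty and irreducible. By sobriety $C$ is the closure of
a unique point $f(y)$, and $\F$ is the family of open neighborhoods of
$f(y)$. Finally, $f(y)$ lies in an open set $W$ if and only if
$V_{y_n}\subset W$ for some $n$, and this is an open condition on $y$. \qef

\no{2.4} We choose nondecreasing functions
$b_n:\{0,1,2,\dots\}\to\{1,2,\dots\}$, starting with $b_1(m)=m+1$, so that
the following hold for all $n\ge1$ and $m\ge0$.
\begin{itemize}
\item[a] If $i\le b_n(m)$, then
$$U_i\subset\bigcup\{U_j: i\to_n j,\ j\le b_{n+1}(m)\}.$$
\item[b] If $i\le b_n(m)$, $k\le b_{n+1}(m)$ and $i\to_n k$, then
$$V_k\subset\bigcup\{U_j: i\to_n j,\ j\le b_{n+1}(m+1)\}.$$
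\end{itemize}
Given $b_n$, the values of $b_{n+1}$ are chosen in order of increasing
$m$. Each value is subject to finitely many requirements. Each requirement
holds for all sufficiently large values, by (\ref{cover}) and the relations
$U_i\ll V_i$ and $V_k\ll V_i$.

For real $t\ge0$ put
$$K_t=\{y\in Y: y_n\le b_n(\fl{nt})\text{ for all }n\}.$$
These sets are compact and increase with $t$.

\no{2.5 Fact:} Let $t\ge0$ and $n\ge0$. If $n\ge1$, let $y\in K_t$. Let $J$
be a set of positive integers $j\le b_{n+1}(\fl{(n+1)t})$, each of which
satisfies $y_n\to_n j$ if $n\ge1$. Let $Z$ be zero-dimensional and let
$g:Z\to\bigcup_{j\in J}U_j$ be continuous. Then there is a continuous map
$\beta:Z\to K_t$ such that
$$f\beta\le g,\qquad \beta(z)_l=y_l\ \text{ for } l\le n,\qquad
\beta(z)_{n+1}\in J .$$
\pr For $l>n$ we define locally constant functions $z\mapsto\beta(z)_l$
with
$$g(z)\in U_{\beta(z)_l},\qquad \beta(z)_l\le b_l(\fl{lt}).$$
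For $l=n+1$, apply 1.5i to the sets $g^{-1}(U_j)$, $j\in J$. Suppose that
the $l$th function has been defined, and consider the clopen set on which
it takes the value $i$. By 2.4a this set is covered by the sets
$g^{-1}(U_j)$ with $i\to_l j$ and
$$j\le b_{l+1}(\fl{lt})\le b_{l+1}(\fl{(l+1)t}).$$
Applying 1.5i on each such clopen set gives the next function.

The resulting map $\beta$ is continuous and takes values in $K_t$. For
every $l>n$ the point $g(z)$ lies in $V_{\beta(z)_l}$. Hence
$f\beta(z)\le g(z)$ by Prop.\ 2.3. \qef

\no{2.6 Th:} Every nonempty Dini space $X$ has a resolution $(P,\pi)$ with
$\dim P\le1$. If $X$ is compact, the resolution may be chosen to contain a
compact open set $P_c$ with $\up\pi(P_c)=X$.
\pr Put
$$P=\{(t,y)\in[0,\infty)\times Y: y\in K_t\},\qquad \pi(t,y)=f(y).$$
The functions $t\mapsto b_n(\fl{nt})$ are upper semicontinuous, so $P$ is
closed in $[0,\infty)\times Y$. For each $a$, the part of $P$ where $t\le a$
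lies in the compact set $[0,a]\times K_a$. Thus $P$ is locally compact,
and $\dim P\le1$ by 1.5. Condition 2.1iii holds with the projection to $Y$
as the only chart.

To verify 2.1i, let $O$ be an open neighborhood of $(t,y)$. Choose $t'>t$
close to $t$, and then $n\ge1$ large, so that $(n+1)(t'-t)\ge1$ and
$$(t',y')\in O\quad\text{whenever } y'\in K_{t'} \text{ and } y'_l=y_l
\text{ for } l\le n.$$
Put $m=\fl{(n+1)t}$ and $W=V_{y_{n+1}}$, which is an open neighborhood of
$f(y)$. We have
$$y_n\le b_n(m),\qquad y_{n+1}\le b_{n+1}(m),\qquad m+1\le\fl{(n+1)t'}.$$
By 2.4b, $W$ is therefore contained in the union of the sets $U_j$ with
$y_n\to_n j$ and $j\le b_{n+1}(\fl{(n+1)t'})$. Given a continuous map
$g:Z\to W$ with $Z$ zero-dimensional, apply 2.5 with $t'$ in place of $t$.
Then $\sigma(z)=(t',\beta(z))$ lies in $O$ and $\pi\sigma\le g$. So $O$
covers $W$.

To verify 2.1ii, let $x\in W$ and choose $j$ with $x\in U_j$ and
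$V_j\subset W$. Apply 2.5 with $t=j$, $n=0$, $J=\{j\}$ and $Z=\{x\}$. This
gives $y\in K_j$ with $f(y)\le x$ and $f(y)\in V_{y_1}=V_j\subset W$.

Now let $X$ be compact. Choose an integer $a\ge0$ so that
$U_1,\dots,U_{a+1}$ cover $X$. By 2.5 with $n=0$, we have $\up f(K_a)=X$
and there is a continuous map $\beta:Y\to K_a$ with $f\beta\le f$. Let
$P_c$ be the quotient of $\{(t,y)\in P:a\le t\le a+1\}$ in which $(a+1,y)$
is identified with $(a,\beta(y))$. The equivalence relation is closed, so
$P_c$ is compact and metrizable. Each point of $P_c$ has a unique
representative $(t,y)$ with $t<a+1$. Thus $P_c$ is a countable union of
copies of compact subsets of $P$, and $\dim P_c\le1$.

Using these representatives, put $\pi(t,y)=f(y)$ on $P_c$; then
$\up\pi(P_c)=X$. Let $W\subset X$ be open. Since $f\beta\le f$, the
preimage of $\pi^{-1}(W)$ under the quotient map is
$$\{(t,y):t<a+1,\ f(y)\in W\}\cup\{(t,y):f\beta(y)\in W\}.$$
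This set is open, so $\pi$ is continuous on $P_c$. The proof of 2.1i
applies to $P_c$ if one takes $t'<a+1$. Two charts suffice for 2.1iii. The
first is $(t,y)\mapsto y$, defined for $a<t<a+1$. The second is defined for
$t\ne a+\frac12$; it sends $(t,y)$ to $y$ if $t<a+\frac12$ and to
$\beta(y)$ if $t>a+\frac12$. Hence the disjoint union of $P$ and $P_c$ is a
resolution of the required kind. \qef

\no{2.7 Remark:} For a resolution, 2.1ii implies that $\pi^{-1}$ is
injective on open sets, and 2.1i implies that $\up\pi(O)$ is open for every
open $O$. It follows that $\pi^{-1}$ preserves interiors of arbitrary
intersections of open sets. The existence of a map with these properties
is the criterion of \cite{HK}, which therefore holds for every Dini space.
We do not use the results of \cite{HK}. The continuous selections in 2.1
allow us to construct a groupoid directly.

\sect{3\ \ Construction of the associated groupoid}

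Let $\Gm$ be a groupoid and let $X$ be a nonempty Dini space which is a
$\Gm$-space. Fix a resolution $(P,\pi)$ as in Th.\ 2.6, with $Y$, $f$ and
charts as in 2.1iii. No compatibility between the resolution and the
action is assumed.

\no{3.1} Let $\mathbb Z_2$ denote the compact group of $2$-adic integers.
Put
$$S=\{(\gm,p,c)\in\Gm\times P\times\mathbb Z_2: s(\gm)=\rho\pi(p)\},
\qquad \theta(\gm,p,c)=\gm\,\pi(p).$$
The space $S$ is closed in the product, so it is second countable, locally
compact and Hausdorff. The groupoid $\Gm$ acts freely on $S$ by left
multiplication in the first coordinate, and $\theta:S\to X$ is continuous
and equivariant. By 2.1ii, using units as first coordinates,
\begin{equation}\label{sep}
W=\up\theta(\theta^{-1}(W))\quad\text{for every open } W\subset X.
\end{equation}

\no{3.2 Fact:} If $O'\subset S$ is open, then $\up\theta(O')$ is open.
\pr Let $(\gm,p,c)\in O'$. Choose open neighborhoods $N$ of $\gm$ and $O$
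of $p$ with $(N\times O\times\{c\})\cap S\subset O'$. Let $W$ be an open
neighborhood of $\pi(p)$ covered by $O$. Since $W\subset\up\pi(O)$, it
follows from 1.3 that $N\cdot W\subset\up\theta(O')$. The set $N\cdot W$ is
open and contains $\theta(\gm,p,c)$, so it also contains every point above
$\theta(\gm,p,c)$. \qef

\no{3.3 Prop:} There are $\Gm$-invariant open sets $D_j\subset S$ and
continuous equivariant maps $\tau_j:D_j\to S$, $j\ge1$, with the following
properties.
\begin{itemize}
\item[i] $\theta\tau_j\le\theta$ on $D_j$.
\item[ii] If $\theta(q')\le\theta(q)$, then every neighborhood of $q'$
contains $\tau_j(q)$ for infinitely many $j$.
\item[iii] Each $\tau_j$ adds a positive integer to the $\mathbb Z_2$
coordinate.
\end{itemize}
\pr Fix countable bases of $\Gm$, $P$ and $X$. For a basic open set
$N\subset\Gm$ put $Y_N=(\rho f)^{-1}(r(N))$, an open subset of $Y$. By
1.5ii there is a continuous map $\eta_N:Y_N\to N$ with $r\eta_N=\rho f$.
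Define $g_N:Y_N\to X$ by
$$g_N(y)=\eta_N(y)^{-1}f(y).$$
For each $N$ and each pair of basic open sets $O\subset P$, $W\subset X$
such that $O$ covers $W$, choose a continuous map
$\sigma_{N,O,W}:g_N^{-1}(W)\to O$ with $\pi\sigma_{N,O,W}\le g_N$. For each
such triple, each chart $\zeta$ and each integer $k\ge1$, put
$$\tau(\gm,p,c)=
\bigl(\gm\,\eta_N(\zeta p),\ \sigma_{N,O,W}(\zeta p),\ c+k\bigr).$$
The domain of $\tau$ is the set of points of $S$ for which $\zeta p$ is
defined and lies in $g_N^{-1}(W)$. It is open and invariant.

Write $y=\zeta p$, $\eta=\eta_N(y)$ and $p_1=\sigma_{N,O,W}(y)$. Since
$f(y)\le\pi(p)$, we have $r(\eta)=\rho\pi(p)=s(\gm)$, so $\gm\eta$ is
defined. Since $\pi(p_1)\le\eta^{-1}f(y)$, we have $\rho\pi(p_1)=s(\eta)$,
so $\tau$ takes values in $S$. Moreover,
$$\gm\eta\,\pi(p_1)\le\gm f(y)\le\gm\,\pi(p).$$
Enumerate the quintuples $(N,O,W,\zeta,k)$ and let $\tau_j$ be the
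corresponding maps. They are continuous and equivariant, and they satisfy
i and iii.

To prove ii, let $q=(\gm,p,c)$ and $q'=(\gm',p',c')$ satisfy
$\theta(q')\le\theta(q)$. Let $N'$, $O$ and $C$ be open neighborhoods of
$\gm'$, $p'$ and $c'$, with $O$ basic. By 1.3 we have $r(\gm)=r(\gm')$, and
$\eta_0=\gm^{-1}\gm'$ satisfies $\pi(p')\le\eta_0^{-1}\pi(p)$. Choose a
chart $\zeta$ so that $y=\zeta p$ satisfies $f(y)=\pi(p)$. Choose a basic
neighborhood $W$ of $\pi(p')$ which is covered by $O$. Then
$\eta_0^{-1}f(y)\in W$.

By continuity there is a basic neighborhood $N$ of $\eta_0$ such that
$$\gm\eta\in N'\quad\text{and}\quad\eta^{-1}f(y)\in W
\qquad\text{for all }\eta\in N\text{ with } r(\eta)=s(\gm).$$
Since $\rho f(y)=r(\eta_0)$, we have $y\in Y_N$, and the above applies to
$\eta=\eta_N(y)$. So the map belonging to $(N,O,W,\zeta,k)$ is defined at
$q$, and it sends $q$ into $N'\times O\times C$ whenever $c+k\in C$. This
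holds for infinitely many $k\ge1$. \qef

\no{3.4} A {\em path} is a sequence
$$\om=(q_0,j_1,q_1,j_2,q_2,\dots),\qquad q_l\in D_{j_l},\quad
q_{l-1}=\tau_{j_l}(q_l)\quad(l\ge1),$$
which is either infinite or ends with some $q_n$, $n\ge0$. In the latter
case it has length $n$. Let $S_n$ be the set of paths of length $n$, so
that $S_0=S$. Such a path is determined by the word $w=j_1\cdots j_n$ and
the point $q_n$. We write it as $(w,q_n)$, and we topologize $S_n$ as the
disjoint union of the open domains of the maps
$\tau_w=\tau_{j_1}\cdots\tau_{j_n}$. Truncation $S_{n+1}\to S_n$ is
continuous.

Let $\Om$ be the set of all paths, and let $S_n^+=S_n\cup\{\infty\}$ be the
one-point compactification. For $\om\in\Om$ let $\om_n\in S_n^+$ be its
initial segment of length $n$, or $\infty$ if $\om$ is shorter than $n$.
This identifies $\Om$ with the set of sequences $(\om_n)$ in
$S\times\prod_{n\ge1}S_n^+$ such that $\om_n$ is the truncation of
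$\om_{n+1}$ whenever $\om_{n+1}\ne\infty$. This set is closed. Hence $\Om$
is second countable, locally compact and Hausdorff, and the map
$\om\mapsto q_0$ is proper.

Let $T$ be the shift, which deletes $(q_0,j_1)$ from a path of positive
length. If $\om$ starts in $D_j$, let $j\om$ be the path with first label
$j$ and $T(j\om)=\om$. By 3.3i, the map $\rho\theta$ is constant along a
path. So $\Gm$ acts on $\Om$ by $\gm\om=(\gm q_0,j_1,\gm q_1,\dots)$, and
this action commutes with $T$.

\no{3.5 Fact:} The shift is a local homeomorphism with open domain, the
action of $\Gm$ on $\Om$ is continuous, and $R=R(T)$ is an amenable
principal r-discrete groupoid. If $\Gm$ is r-discrete, then $\dim\Om\le1$.
\pr The maps $T$ and $\om\mapsto j\om$ are mutually inverse bijections
between the open sets $\{j_1=j\}$ and $\{q_0\in D_j\}$. We check their
continuity, and that of the action, one coordinate at a time. Let
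$\om^k\to\om$ in the relevant domain, and let $\gm_k\to\gm$. Convergence is
clear in each coordinate where the proposed limit is not $\infty$. In the
remaining coordinates we must exclude a subsequence with a finite limit.
Along any subsequence, the following hold.
\begin{itemize}
\item[i] If $(j\om^k)_{n+1}\to(jw,q)$, then $\om^k_n\to(w,q)$, so
$\om_n\ne\infty$.
\item[ii] If $(T\om^k)_n\to(w,q)$, then $\tau_w(q)$ is the vertex $q_1$ of
$\om$, which lies in $D_j$. Thus $\om^k_{n+1}\to(jw,q)$, so
$\om_{n+1}\ne\infty$.
\item[iii] If $(\gm_k\om^k)_n\to(w,q)$, then $\om^k_n\to(w,\gm^{-1}q)$, so
$\om_n\ne\infty$.
\end{itemize}
This proves continuity. By 1.6, $R$ is amenable and r-discrete. If
$T^m\om=T^n\om$, then $q_m=q_n$, and 3.3iii forces $m=n$. So $R$ is
principal.

If $\Gm$ is r-discrete, then $S\to P\times\mathbb Z_2$ is a local
homeomorphism, so $\dim S_n\le1$ for all $n$. The image of $\Om$ in
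$S\times S_1^+\times\dots\times S_n^+$ is a union of copies of the
$\sigma$-compact spaces $S_0,\dots,S_n$. It therefore has dimension at most
one, and $\Om$ is the inverse limit of these images. \qef

\no{3.6} Along a path one has $\theta(q_0)\le\theta(q_1)\le\cdots$. The
closure of this chain is irreducible, so it is the closure of a unique
point $\Theta(\om)\in X$. For open $W\subset X$,
$$\Theta^{-1}(W)=\{\om:\theta(q_l)\in W\text{ for some } l\}.$$
Thus $\Theta:\Om\to X$ is continuous. It extends $\theta$, is constant on
$R$-orbits, and is $\Gm$-equivariant.

\no{3.7 Prop:} The map $W\mapsto\Theta^{-1}(W)$ is an order isomorphism
from the open subsets of $X$ onto the open $R$-invariant subsets of $\Om$.
The map $\Theta$ is open and surjective, and it identifies $X$ with the
quasi-orbit space of $R$.
\pr By (\ref{sep}), $\Theta^{-1}(W)\subset\Theta^{-1}(W')$ implies
$W\subset W'$. Let $M\subset\Om$ be open and $R$-invariant. The set $M_0$
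of paths of length zero in $M$ is open in $S$, so $W=\up\theta(M_0)$ is
open by 3.2. We claim that $M=\Theta^{-1}(W)$.

Let $\om\in M$. Some initial segment of $\om$ lies in $M$: either $\om$ is
finite, or its initial segments converge to it. The last vertex $q_l$ of
this segment lies in $M_0$ by invariance. Hence $\theta(q_l)\in W$, and
$\om\in\Theta^{-1}(W)$.

Conversely, suppose that $\theta(q_l)\in W$ for some vertex $q_l$ of $\om$.
Choose $q'\in M_0$ with $\theta(q')\le\theta(q_l)$. By 3.3ii there are
indices $i_k\to\infty$ with $\tau_{i_k}(q_l)\to q'$. For $n\ge1$, only
finitely many first labels occur in a compact subset of $S_n$. Therefore
the paths $i_kT^l\om$ converge in $\Om$ to the path $q'$ of length zero.
They eventually lie in $M$, and they all lie in the orbit of $\om$. So
$\om\in M$, and the claim follows.

To prove surjectivity, fix $x\in X$ and put
$F=\Theta^{-1}(\overline{\{x\}})$, a closed invariant set. By the first
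assertion, $\Theta^{-1}(W)$ meets $F$ if and only if $x\in W$. In
particular $F$ is nonempty.

Let $W$ be an open neighborhood of $x$. We show that $\Theta^{-1}(W)\cap F$
is dense in $F$. If an open subset of $\Om$ meets $F$, then its saturation
is $\Theta^{-1}(W')$ for some open $W'$ containing $x$. The set
$\Theta^{-1}(W\cap W')$ meets $F$. Thus the saturation meets the invariant
set $\Theta^{-1}(W)\cap F$, and so does the open set itself.

By Baire's theorem there is $\om\in F$ such that $\Theta(\om)$ lies in
every member of a countable neighborhood base of $x$. Then
$x\le\Theta(\om)\le x$, so $\Theta(\om)=x$.

An open subset of $\Om$ has the same image under $\Theta$ as its
saturation $\Theta^{-1}(W)$, and this image is $W$. So $\Theta$ is open.
Finally, two paths have the same orbit closure exactly when they lie in the
same open invariant sets, that is, when they have the same image under
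$\Theta$. \qef

\sect{4\ \ Primitive ideal spaces}

\no{4.1 Th:} For a nonempty topological space $X$ the following are
equivalent.
\begin{itemize}
\item[i] $X$ is second countable, locally compact and sober.
\item[ii] $X$ is homeomorphic to the primitive ideal space of a separable
C*-algebra.
\item[iii] $X$ is homeomorphic to the primitive ideal space of a separable
nuclear C*-algebra which has a diagonal.
\item[iv] There is an amenable principal r-discrete groupoid $R$, with
$\dim R^0\le1$, such that $X$ is homeomorphic both to the quasi-orbit space
of $R$ and to $\Prim\cs(R)$.
\end{itemize}
If these conditions hold and $X$ is compact, then $R^0$ may be taken
compact, so that $\cs(R)$ is unital.
\pr The implications iv $\Rightarrow$ iii $\Rightarrow$ ii $\Rightarrow$ i
follow from 1.7 and 1.2. Assume i, and apply \S 3 with $\Gm$ a point. By
3.5 and Prop.\ 3.7, the groupoid $R$ is amenable, principal and
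r-discrete, its unit space has dimension at most one, and its quasi-orbit
space is $X$. By 1.7 and Prop.\ 3.7, the map
\begin{equation}\label{ideals}
W\mapsto\cs(R|_{\Theta^{-1}(W)})
\end{equation}
is an order isomorphism from the open subsets of $X$ onto the ideals of
$\cs(R)$. Both $X$ and $\Prim\cs(R)$ are sober, so (\ref{ideals}) is
induced by a homeomorphism.

If $X$ is compact, take $P_c$ as in Th.\ 2.6. The set $\Om_c$ of paths
which start in $P_c\times\mathbb Z_2$ is compact and open. Its saturation
is $\Theta^{-1}(W)$ for an open set $W$ containing $\pi(P_c)$, and so
$W=X$. Thus $\Om_c$ meets every orbit. The groupoid $R|_{\Om_c}$ then has
the same quasi-orbit space as $R$, and its C*-algebra is a full corner of
$\cs(R)$. It satisfies iv. \qef

\no{4.2 Th:} Let $\Gm$ be a groupoid and $X$ a nonempty $\Gm$-space.
\begin{itemize}
\item[i] $X$ is equivariantly homeomorphic to the spectrum of a saturated
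Fell bundle over $\Gm$ if and only if $X$ is a Dini space.
\item[ii] The bundle can be chosen continuous if and only if, in addition,
$\rho:X\to\Gm^0$ is open.
\end{itemize}
In both cases the bundle may be taken to be a semi-direct product
$\Gm\times_\alpha\cs(R)$, where $R$ is an amenable principal r-discrete
groupoid and $\alpha$ is induced by an action of $\Gm$ on $R$.
\pr The conditions are necessary by 1.2 and 1.4. Let $X$ be a Dini space,
let $R$ be as in \S 3, and put $A=\cs(R)$. The map
$\rho\Theta:\Om\to\Gm^0$ is continuous and constant on $R$-orbits, so it
makes $A$ a $C_0(\Gm^0)$-algebra. By 1.7 the fiber over $u\in\Gm^0$ is
$\cs(R(u))$, where $R(u)$ is the restriction of $R$ to
$(\rho\Theta)^{-1}(u)$.

Regard the underlying space of $\Gm$ as a trivial groupoid. Its product
with $R$ is amenable, principal and r-discrete, with C*-algebra
$C_0(\Gm)\otimes A$. The groupoids
$$s^*R=\{(\gm,h):h\in R(s(\gm))\},\qquad
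r^*R=\{(\gm,h):h\in R(r(\gm))\}$$
are restrictions of this product to closed invariant sets. By 1.7 their
C*-algebras are the quotients $s^*A$ and $r^*A$ of $C_0(\Gm)\otimes A$.

The action of $\Gm$ on $\Om$ is continuous and commutes with $T$. Hence
$$\gm(\om,k,\om')=(\gm\om,k,\gm\om')$$
defines a continuous action on $R$, and $(\gm,h)\mapsto(\gm,\gm h)$ is an
isomorphism of topological groupoids $s^*R\to r^*R$. It induces an
isomorphism $\alpha:s^*A\to r^*A$ of $C_0(\Gm)$-algebras. The fiber
$\alpha_\gm$ is induced by $h\mapsto\gm h$, so $\alpha$ is an action.

For $\om\in\Om$ let $\lambda_\om$ be the regular representation of $A$ on
the $\ell^2$ space of the orbit of $\om$. It is irreducible, and it factors
through the fiber over $\rho\Theta(\om)$. Its kernel corresponds to the
complement of the orbit closure of $\om$, which is
$\Theta^{-1}(X\setminus\overline{\{\Theta(\om)\}})$. So the homeomorphism
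$X\to\Prim A$ given by (\ref{ideals}) sends $\Theta(\om)$ to
$\ker\lambda_\om$. The representation $\lambda_\om\circ\alpha_\gm^{-1}$ is
unitarily equivalent to $\lambda_{\gm\om}$. Since $\Theta$ is equivariant
and surjective, the homeomorphism is equivariant. Thus
$\Gm\times_\alpha A$ has spectrum $X$.

If $\rho$ is open, then $A$ is a continuous bundle by 1.4. So is its
pull-back by $s$, which is the Banach bundle underlying
$\Gm\times_\alpha A$. \qef

\no{4.3 Cor:} Every separable C*-algebra has the same lattice of closed
ideals as some separable nuclear C*-algebra with a diagonal. The lattices
which occur are exactly the distributive continuous lattices with a
countable base.
\pr The first statement follows from Th.\ 4.1. By Hofmann--Lawson duality
\cite{HL}, the lattices in the second statement are precisely the lattices
of open sets of Dini spaces. \qef

\no{4.4} Kirchberg's classification theorem states that two separable
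nuclear $\Ot$-absorbing C*-algebras, which are both stable or both unital,
are isomorphic if and only if their primitive ideal spaces are homeomorphic
(see \cite{Ga}). We can now give the range of this invariant, together with
a groupoid model for each algebra.

\no{Cor:} The map $A\mapsto\Prim A$ induces a bijection from the
isomorphism classes of stable separable nuclear $\Ot$-absorbing C*-algebras
onto the homeomorphism classes of Dini spaces. The unital algebras
correspond in the same way to the compact Dini spaces. Every algebra in
either class is the C*-algebra of an amenable r-discrete groupoid, and has
a diagonal whose spectrum has dimension at most one.
\pr The zero algebra corresponds to the empty space. Given a nonempty Dini
space $X$, take $R$ as in Th.\ 4.1, with $R^0$ compact if $X$ is compact.
The algebras $\cs(R)\otimes\Ot\otimes\mathcal K$ and $\cs(R)\otimes\Ot$ have
primitive ideal space $X$. The first is stable, and the second is unital
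when $X$ is compact. By the classification theorem these exhaust the two
classes.

Both $\Ot$ and $\mathcal K$ are C*-algebras of amenable r-discrete
groupoids, so the same holds for these tensor products. By \cite{SW}, $\Ot$
has a diagonal with Cantor spectrum. Its tensor product with $C_0(R^0)$,
and with the usual diagonal of $\mathcal K$ in the stable case, is a
diagonal of the required kind. \qef

\no{4.5 Examples:}
\begin{itemize}
\item[i] The bound on the dimension in 4.1iv is sharp. The map from a unit
space onto its quasi-orbit space is continuous and open. So if $R^0$ is
zero-dimensional, then $X$ has a base of compact open sets. This fails for
$X=[0,1]$.
\item[ii] Let $G$ be any second countable locally compact group, for
instance a free group. Then $\Prim C^*(G)$ is the quasi-orbit space of an
amenable r-discrete equivalence relation on a space of dimension at most
one.
\item[iii] Take $X=\Gm^0$ in Th.\ 4.2. One obtains an action of $\Gm$ on a
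continuous bundle of simple nuclear C*-algebras, which preserves a diagonal
and is free on its spectrum.
\end{itemize}

\sect{5\ \ Morita equivalence}

In this section $\Gm$ is r-discrete, $X$ is a nonempty Dini $\Gm$-space,
and $E=\Gm\times_\alpha\cs(R)$ is the bundle constructed in Th.\ 4.2. The
algebra $\cs(E)$ is defined as in \cite[\S 3]{Ku2}. It has a faithful
conditional expectation onto $C_0(E^0)=\cs(R)$.

\no{5.1 Th:} The algebra $\cs(E)$ has $C_0(\Om)$ as a diagonal, and it is
strong Morita equivalent to the C*-algebra of an amenable principal
r-discrete groupoid. In particular it is nuclear. Its ideal lattice is
isomorphic to the lattice of $\Gm$-invariant open subsets of $X$.
\pr Let $H=\{(\gm,h):h\in R(s(\gm))\}$ be the semi-direct product groupoid.
The element $(\gm,h)$ has source $s(h)$ and range $\gm\,r(h)$, and
$$(\gm_1,h_1)(\gm_2,h_2)=(\gm_1\gm_2,(\gm_2^{-1}h_1)h_2).$$
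This groupoid is r-discrete, with unit space $\Om$.

A function $\varphi\in C_c(H)$ gives the section
$\gm\mapsto\varphi(\gm,\cdot)$ of $E$, and this embeds $C_c(H)$ as a dense
*-subalgebra of $\cs(E)$. The composite of the expectations
$\cs(E)\to\cs(R)\to C_0(\Om)$ is faithful, and on $C_c(H)$ it is
restriction to the unit space. This property characterizes the reduced norm
(see \cite[3.11]{Ku2}). Hence $\cs(E)\cong\cs(H)$.

Suppose that $(\gm,(\om,m-n,\om'))$, with $T^m\om=T^n\om'$, has equal range
and source. Then $\om'=\gm\om$, so the vertices of $\om$ satisfy
$q_m=\gm q_n$. Since $\Gm$ does not change the $\mathbb Z_2$ coordinate,
3.3iii gives $m=n$. Since $\Gm$ acts freely on $S$, the element $\gm$ is a
unit. Thus $H$ is principal, and $C_0(\Om)$ is a diagonal.

Let $\Om_1$ be the set of paths for which the $\Gm$ coordinate of $q_0$ is
a unit. It is clopen, and the action map $\Gm*\Om_1\to\Om$ is a
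homeomorphism. So the map $\kappa:\Om\to\Om_1$, which sends a path to the
unique point of $\Om_1$ in its $\Gm$-orbit, is a local homeomorphism. Let
$T_1$ be the restriction of $\kappa T$ to the paths of positive length in
$\Om_1$. It is a local homeomorphism, and $\kappa T=T_1\kappa$. Therefore
$$(\gm,(\om,k,\om'))\mapsto(\gm\om,k,\om')$$
is a continuous morphism $H|_{\Om_1}\to R(T_1)$ which is the identity on
units.

This morphism is injective because $H$ is principal. If
$T_1^m\nu=T_1^n\om'$, then $T^m\nu=\gm T^n\om'$ for some $\gm$, and
$(\nu,m-n,\om')$ is the image of $(\gm,(\gm^{-1}\nu,m-n,\om'))$. So the
morphism is also surjective. It is open because it commutes with the source
maps, which are local homeomorphisms. Thus $H|_{\Om_1}\cong R(T_1)$, and
this groupoid is amenable by 1.6.

The set $\Om_1$ meets every orbit of $H$, so $\cs(H|_{\Om_1})$ is a full
corner of $\cs(H)$. This gives the Morita equivalence. By 1.7, the ideals
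of $\cs(E)$ correspond to the open $H|_{\Om_1}$-invariant subsets of
$\Om_1$, and hence to the open $H$-invariant subsets of $\Om$. These are
the open sets invariant under both $R$ and $\Gm$. By Prop.\ 3.7 they are
the sets $\Theta^{-1}(W)$ with $W\subset X$ open and $\Gm$-invariant. \qef

\no{5.2 Remark:} When $\Gm$ is a countable group and $X$ is a point,
Th.\ 5.1 gives an action on a simple nuclear C*-algebra whose reduced
crossed product is simple and nuclear. Actions of this kind for
non-amenable groups were first found by Suzuki \cite{Su}; see also
\cite{OS}.

\end{document}
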